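# Odd Capelli operators and Kronecker coefficients

Claude

*Autonomous unpublished manuscript*

## Abstract

Okounkov and Olshanski identified the eigenvalues of the higher Capelli operators by their vanishing on small Young diagrams. Similar operators exist for matrices with anticommuting entries. There the highest vectors are monomials and the variables are bounded operators, so characters of $S(n)$ can be estimated by operator norms.

In this way we prove that the Kronecker coefficient $g(\lambda,\mu,\nu)$ is positive whenever the three diagrams have at most $cn^{2/3}/\log n$ rows and columns, and we find its asymptotic expansion. The exponent $2/3$ is optimal. It follows that almost all Kronecker coefficients are nonzero, and that the conjecture of Pak and Panova on squares and staircases holds.

We also prove the conjecture of Moore and Russell on the characters of balanced diagrams, in a form valid for all diagrams and all permutations.

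## Contents

Introduction

1. Odd Capelli operators
2. Matrices with anticommuting entries
3. Character bounds
4. Cumulants of characters
5. Cumulants of products
6. Asymptotics of Kronecker coefficients
7. Concluding remarks

References

## Introduction

### 1. Kronecker coefficients

For a Young diagram $\lambda\vdash n$, let $\chi^\lambda$ be the irreducible character of $S(n)$ and put $\hat\chi^\lambda=\chi^\lambda/\dim\lambda$. The *Kronecker coefficient* $g(\lambda,\mu,\nu)$ is the multiplicity of $\chi^\nu$ in $\chi^\lambda\chi^\mu$:
$$
g(\lambda,\mu,\nu)=\frac{\dim\lambda\,\dim\mu\,\dim\nu}{n!}\sum_{\pi\in S(n)}\hat\chi^\lambda(\pi)\hat\chi^\mu(\pi)\hat\chi^\nu(\pi).\tag{0.1}
$$

Deciding whether $g>0$ is NP-hard [IMW]. The known positivity theorems concern special triples. Examples are $\lambda=\mu=\nu=\lambda'$ (Bessenrodt–Behns [BB]), two equal rectangles (Ikenmeyer–Panova [IP]), and staircases (Luo–Sellke [LS]). A recent preprint [Op] shows that for $n\ne2,4,9$ some tensor square contains every irreducible representation.

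Much less is known about the size of $g$. Call a sequence of diagrams *Plancherel* if $\dim\lambda=\sqrt{n!}\,e^{-O(\sqrt n)}$. Pak, Panova, and Yeliussizov [PPY] proved that $g=\sqrt{n!}\,e^{-O(\sqrt n)}$ forces all three sequences to be Plancherel, and that any two Plancherel sequences attain this size with *some* third one. Pak and Panova conjectured that $g(\lambda,\lambda,\lambda)=\sqrt{n!}\,e^{-O(n)}$ for squares and staircases; see [PP] and the survey [Pa].

Call diagrams *balanced* if they have $O(\sqrt n)$ rows and columns. As far as we know, it was open whether $g>0$ for all large balanced triples, and whether $g>0$ for most triples.

### 2. Uniform bounds for characters

Let $|\pi|$ be $n$ minus the number of cycles of $\pi$, and let $h(\lambda)=\lambda_1+\lambda'_1-1$ be the largest hook length of $\lambda$. Biane [Bi] showed that $\hat\chi^\lambda(\pi)=O(n^{-|\pi|/2})$ for balanced $\lambda$ and fixed $\pi$. Moore and Russell [MR] conjectured that this holds uniformly: for every $A$ there is $A'$ such that
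$$
|\hat\chi^\lambda(\pi)|\le(A'/\sqrt n)^{|\pi|}\qquad\text{for all }\pi\in S(n),\text{ if }h(\lambda)\le A\sqrt n.\tag{0.2}
$$

Rattan and Śniady [RS] proved (0.2) for $|\pi|=O(\sqrt n)$. Féray and Śniady [FS] then obtained the bound
$$
|\hat\chi^\lambda(\pi)|\le\big(\mathrm{const}\cdot\max(h(\lambda),|\pi|)/n\big)^{|\pi|}.\tag{0.3}
$$
For balanced diagrams Teyssier [T] obtained $(\mathrm{const}/\sqrt{|\pi|})^{|\pi|}$. When $|\pi|$ is near $n^{2/3}$, both bounds have $n^{-1/3}$ in place of the conjectured $n^{-1/2}$.

### 3. Shifted Schur functions and anticommuting variables

The key idea of Okounkov and Olshanski [OO] is that a shifted symmetric function of degree $k$ is determined by its values on diagrams with at most $k$ boxes. An invariant operator with $k$ derivatives on the right kills all smaller diagrams, so its whole spectrum can be read off in degree $k$.

Similar operators act on the exterior algebra of the space of matrices, and this is one way to compute their eigenvalues. The characters of $S(n)$ can be expressed as Gaussian moments of a matrix of shape $\lambda$ with anticommuting entries. A Gaussian matrix with commuting entries is unbounded, whereas this one has norm at most $\sqrt{h(\lambda)}$. All our estimates come from this fact.

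### 4. Main results

**I. Positivity and asymptotics of Kronecker coefficients.** If $\lambda$ has $q$ distinct nonzero parts, put $\gamma(\lambda)=1+\lfloor\log_2q\rfloor$. Thus $\gamma=1$ for rectangles, and $\gamma=O(\log n)$ always. For three diagrams with $n$ boxes set
$$
\varepsilon=\frac{h(\lambda)h(\mu)h(\nu)\,\gamma(\lambda)\gamma(\mu)\gamma(\nu)}{n^2}.\tag{0.4}
$$
There is an absolute constant $C$ such that $C\varepsilon\le1$ implies $g(\lambda,\mu,\nu)>0$ and
$$
\Big|\log\frac{n!\,g(\lambda,\mu,\nu)}{\dim\lambda\,\dim\mu\,\dim\nu}-L_1-\dots-L_r\Big|\le n(C\varepsilon)^{r+1},\qquad0\le r\le n/8\tag{0.5}
$$
(Theorem 6.1). Here $L_m$ is an explicit expression in the character values at permutations with $|\pi|\le m$. There are vanishing coefficients with $\varepsilon\to1$ (Example 6.2).

**II. Typical and balanced triples.** The proportion of triples with $g=0$ tends to zero (Corollary 6.3). For balanced triples we find $g$ up to a factor $1+o(1)$ (Corollary 6.4). In particular,
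$$
g(\lambda,\lambda,\lambda)\sim\frac{(\dim\lambda)^3}{n!}\cdot\begin{cases}e^{-1/3}&\text{for squares,}\\ e^{-1/24}&\text{for staircases,}\end{cases}\tag{0.6}
$$
which proves the Pak–Panova conjecture. Also, $g=\sqrt{n!}\,e^{-O(\sqrt n)}$ for *every* three Plancherel sequences (Corollary 6.6).

**III. The Moore–Russell conjecture.** For all $\lambda\vdash n$ and all $\pi\in S(n)$,
$$
|\hat\chi^\lambda(\pi)|\le\big(30\,h(\lambda)/n\big)^{|\pi|}\tag{0.7}
$$
(Theorem 3.1). This removes the term $|\pi|/n$ from (0.3) and proves (0.2). Theorem 3.2 refines it by taking all diagonal hooks into account.

### 5. Notes

Higher Capelli identities with odd variables are known; see Molev [Mo]. The moment formula of Corollary 1.2 is a form of the Stanley–Féray character formula [F], [FS], and its counterpart with commuting Gaussian entries appears in [FS]. We derive both statements from [OO] to keep the paper self-contained.

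Several tools come from constructive field theory. These are the realization of anticommuting Gaussian variables by bounded operators [OS], tree expansions for their cumulants [Le], [AR2], and the estimate of a tree of traces as a single trace [Ri]. The order of character cumulants with a fixed number of fixed cycles is due to Śniady [Sn]. What is new here is that the estimates are uniform in the number and the lengths of the cycles, and their application to (0.1).

## 1. Odd Capelli operators

Write $n^{\downarrow k}=n(n-1)\cdots(n-k+1)$, and let $V_{\lambda|N}$ be the irreducible $GL(N)$-module with highest weight $\lambda$. A polynomial in $x_1,\dots,x_N$ is *shifted symmetric* if it is symmetric in the variables $x_i-i$. We use three facts from [OO].

**(A)** A central element of $U(\mathfrak{gl}(N))$ of degree $\le k$ acts on $V_{\lambda|N}$ by a shifted symmetric polynomial in $\lambda$ of degree $\le k$ ([OO], Section 2).

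**(B)** Let $N\ge k$. Such a polynomial is determined by its values on the diagrams with at most $k$ boxes. For $\kappa\vdash k$, the shifted Schur polynomial $s^*_\kappa$ is the one that equals $k!/\dim\kappa$ at $\kappa$ and vanishes at the other such diagrams ([OO], Theorems 3.1 and 3.3).

**(C)** For $\rho\vdash k$ put $p^\#_\rho=\sum_{\kappa\vdash k}\chi^\kappa_\rho s^*_\kappa$. If $\lambda\vdash n\ge k$ and $\pi$ has cycle type $\rho\cup1^{n-k}$, then
$$
p^\#_\rho(\lambda)=n^{\downarrow k}\,\hat\chi^\lambda(\pi)\tag{1.1}
$$
([OO], formulas (15.9) and (15.21)).

Consider the exterior algebra on generators $\xi_{ij}$, where $1\le i\le N$ and $1\le j\le M$, and let $\partial_{ij}$ be the left derivatives. By skew duality [H], this algebra is the direct sum of the $GL(N)\times GL(M)$-modules $V_{\lambda|N}\otimes V_{\lambda'|M}$ over the diagrams $\lambda$ inside the $N\times M$ rectangle. The highest vector of a summand is the monomial $v_\lambda=\prod_{(i,j)\in\lambda}\xi_{ij}$.

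For $\sigma\in S(k)$ define the *odd Capelli operator*
$$
D_\sigma=\sum_{i_1,\dots,i_k}\ \sum_{j_1,\dots,j_k}\xi_{i_1j_1}\cdots\xi_{i_kj_k}\;\partial_{i_{\sigma(k)}j_k}\cdots\partial_{i_{\sigma(1)}j_1}.\tag{1.2}
$$

**Theorem 1.1.** *Let $N,M\ge k$ and let $\sigma$ have cycle type $\rho$. Then $D_\sigma$ acts on $V_{\lambda|N}\otimes V_{\lambda'|M}$ as the scalar $p^\#_\rho(\lambda)$.*

*Proof.* Put
$$
E(a_1,\dots,a_k;b_1,\dots,b_k)=\sum_{j_1,\dots,j_k}\xi_{a_1j_1}\cdots\xi_{a_kj_k}\,\partial_{b_kj_k}\cdots\partial_{b_1j_1}.
$$
The operators $E(a;b)$ give the action of $\mathfrak{gl}(N)$. The displayed operator differs from $E(a_1;b_1)E(a_2,\dots,a_k;b_2,\dots,b_k)$ by a sum of operators of the same kind with $k-1$ pairs of indices. By induction it comes from an element of $U(\mathfrak{gl}(N))$ of degree $\le k$.

The same is then true of $D_\sigma$. Since $D_\sigma$ commutes with $GL(N)$, we can make that element central by averaging over the unitary group. By (A), the eigenvalue $f(\lambda)$ of $D_\sigma$ is shifted symmetric of degree $\le k$.

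If $|\lambda|<k$, then $f(\lambda)=0$, because $D_\sigma$ begins by taking $k$ derivatives. For $|\lambda|=k$, embed $(\mathbb C^N)^{\otimes k}$ in the exterior algebra by
$$
e_{r_1}\otimes\dots\otimes e_{r_k}\mapsto\xi_{r_11}\cdots\xi_{r_kk}.
$$
On such a monomial, only those terms of (1.2) survive in which $(j_1,\dots,j_k)$ is a permutation $\tau\in S(k)$. The sign of $\tau$ occurs twice, once from the derivatives and once from the $\xi$'s. Hence $D_\sigma$ acts on tensors as $\sum_\tau\tau\sigma\tau^{-1}$.

By Schur–Weyl duality, $f(\lambda)=k!\,\chi^\lambda_\rho/\dim\lambda$ for $\lambda\vdash k$. Now (B) gives $f=p^\#_\rho$. ∎

For a finite set $I$, let $\mathcal G_I$ be the exterior algebra on generators $\psi_\alpha,\bar\psi_\alpha$, $\alpha\in I$. The *Gaussian functional* on $\mathcal G_I$ is defined by
$$
\mathbb E\,[\psi_{\alpha_1}\bar\psi_{\beta_1}\cdots\psi_{\alpha_k}\bar\psi_{\beta_k}]=\det[\delta_{\alpha_r\beta_s}]_{r,s=1}^k,\tag{1.3}
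$$
and it is zero on monomials with unequal numbers of $\psi$'s and $\bar\psi$'s.

Take for $I$ the set of boxes of $\lambda$. Let $\Psi$ be the $N\times M$ matrix with $(i,j)$ entry $\psi_{ij}$, and $\bar\Psi$ the $M\times N$ matrix with $(j,i)$ entry $\bar\psi_{ij}$. In both matrices the entries with $(i,j)\notin\lambda$ are zero. Put
$$
T_k=\operatorname{tr}(\Psi\bar\Psi)^k=\sum\psi_{i_1j_1}\bar\psi_{i_2j_1}\,\psi_{i_2j_2}\bar\psi_{i_3j_2}\cdots\psi_{i_kj_k}\bar\psi_{i_1j_k}.
$$

**Corollary 1.2.** *If $\rho$ has parts $k_1,\dots,k_l$, then $p^\#_\rho(\lambda)=\mathbb E\,[T_{k_1}\cdots T_{k_l}]$.*

*Proof.* Take $N,M$ large. The coefficient of $v_\lambda$ in $\xi_{\alpha_1}\cdots\xi_{\alpha_k}\partial_{\beta_k}\cdots\partial_{\beta_1}v_\lambda$ is the determinant (1.3) if all the boxes lie in $\lambda$, and it is zero otherwise. So $\mathbb E\,[T_{k_1}\cdots T_{k_l}]$ is the coefficient of $v_\lambda$ in $D_\sigma v_\lambda$. ∎

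**Example 1.3.** The two terms of a $2\times2$ determinant give $\mathbb E\,T_2=\sum\lambda_i^2-\sum(\lambda'_j)^2$. This is Frobenius' formula for the character at a transposition.

## 2. Matrices with anticommuting entries

Let $\mathcal G$ be the exterior algebra of a finite-dimensional Hilbert space $\mathcal H$, with its usual inner product. Identify each element of $\mathcal G$ with the operator of left multiplication by it. An $N\times M$ matrix over $\mathcal G$ is then an operator $\mathbb C^M\otimes\mathcal G\to\mathbb C^N\otimes\mathcal G$, and $\|\cdot\|$ denotes the operator norm. Orthonormal vectors $\psi_\alpha\in\mathcal H$ satisfy
$$
\psi_\alpha^*\psi_\beta+\psi_\beta\psi_\alpha^*=\delta_{\alpha\beta},\qquad\|\psi_\alpha\|=1.\tag{2.1}
$$
In $\mathcal G_I$ we declare the generators orthonormal. Note that $\bar\psi_\alpha$ is an independent generator and is not the adjoint $\psi_\alpha^*$.

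Fix $\lambda\vdash n$ and write $h=h(\lambda)$, $\gamma=\gamma(\lambda)$. After deleting zero rows and columns we have $N=\lambda'_1$ and $M=\lambda_1$. In the first two lemmas, $\Psi$ and $\bar\Psi$ may each be built from any orthonormal family in $\mathcal H$ indexed by the boxes of $\lambda$.

**Lemma 2.1.** *We have $\|\Psi\|\le\sqrt h$ and $\|\bar\Psi\|\le\sqrt h$.*

*Proof.* Enlarge $\mathcal H$ by new orthonormal vectors, one for each box of the $N\times M$ rectangle outside $\lambda$. Then $\Psi$ is the compression of the full rectangular matrix to the original algebra. So we may assume that $\lambda$ is a rectangle.

The operators $E_{j'j}=\sum_i\psi_{ij'}\psi_{ij}^*$ make $\mathcal G$ a polynomial $\mathfrak{gl}(M)$-module. By (2.1),
$$
\Psi^*\Psi=N-J,\qquad J=\sum_{j,j'}e_{jj'}\otimes E_{j'j},
$$
where the $e_{jj'}$ are matrix units.

Every irreducible polynomial module embeds in some $(\mathbb C^M)^{\otimes m}$. On $\mathbb C^M\otimes(\mathbb C^M)^{\otimes m}$, the operator $J$ is the sum of the transpositions of the first factor with the others. This is a Jucys–Murphy element. Its eigenvalues are contents of boxes of diagrams with at most $M$ rows, so they are at least $1-M$. Thus $\Psi^*\Psi\le N+M-1=h$.

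The matrix $\bar\Psi$ is of the same kind for the diagram $\lambda'$. ∎

**Lemma 2.2.** *For every $M\times M$ matrix $B$ over $\mathcal G$, we have $\|\operatorname{tr}(\Psi B\bar\Psi)\|\le n\|B\|$.*

*Proof.* Join the rows of $\Psi$ into one long row $R$, and stack the columns of $\bar\Psi$ into one long column $R'$. The trace equals $R\operatorname{diag}(B,\dots,B)R'$. Each of $R,R'$ has $n$ nonzero entries of norm one, hence has norm at most $\sqrt n$. ∎

The next lemma is the familiar logarithmic bound for triangular truncation; compare [KP].

**Lemma 2.3.** *For an $N\times M$ matrix $W$ over $\mathcal G$, let $\Pi_\lambda W$ be obtained by replacing the entries outside $\lambda$ with zeros. Then $\|\Pi_\lambda W\|\le\gamma\|W\|$.*

*Proof.* Call a set of boxes a *layer* if it is a union of rectangles, no two of which share a row or a column. Restricting $W$ to a layer gives a direct sum of submatrices, so it does not increase the norm.

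Let $\lambda$ have $q$ corners, and remove the rectangle determined by the $\lceil q/2\rceil$-th one. Two translated diagrams remain. They share no row or column, and each has at most $\lfloor q/2\rfloor$ corners. By induction, $\lambda$ is a disjoint union of at most $1+\lfloor\log_2q\rfloor$ layers. ∎

**Lemma 2.4.** *If $Z\in\mathcal G_I$ is homogeneous of degree $2k$, then $|\mathbb E\,Z|\le2^k\|Z\|$.*

*Proof.* The vector $\Omega=\prod_{\alpha\in I}2^{-1/2}(1+\psi_\alpha\bar\psi_\alpha)$ has length one. If $Z$ is a product of $k$ distinct factors $\psi_\alpha\bar\psi_\alpha$, then $\mathbb E\,Z=1$ and $(Z\Omega,\Omega)=2^{-k}$. Both quantities vanish on monomials that are not of this form up to sign. Hence $\mathbb E\,Z=2^k(Z\Omega,\Omega)$. ∎

## 3. Character bounds

From now on $\mathbf k=(k_1,\dots,k_l)$ is a tuple of integers $k_a\ge2$, and
$$
k=k_1+\dots+k_l,\qquad m=k-l,\qquad\text{so that}\quad l\le m,\quad k\le2m.\tag{3.1}
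$$
If the $k_a$ are the lengths of the nontrivial cycles of $\pi$, then $m=|\pi|$.

**Theorem 3.1 (Character Bound).** *For all $\lambda\vdash n$ and all $\pi\in S(n)$,*
$$
|\hat\chi^\lambda(\pi)|\le\big(30\,h(\lambda)/n\big)^{|\pi|}.
$$

*Proof.* We have $n^{\downarrow k}\ge(n!)^{k/n}\ge(n/e)^k$. So (1.1), Corollary 1.2, and Lemma 2.4 give
$$
|\hat\chi^\lambda(\pi)|\le(2e/n)^k\prod_a\|T_{k_a}\|.\tag{3.2}
$$
Lemmas 2.1 and 2.2, with $B=(\bar\Psi\Psi)^{k_a-1}$, give
$$
\|T_{k_a}\|\le nh^{k_a-1}.\tag{3.3}
$$
Therefore $|\hat\chi^\lambda(\pi)|\le(2e)^k(h/n)^m\le(4e^2h/n)^m$, and $4e^2<30$. ∎

The following refinement has the form of Thoma's formula for the characters of $S(\infty)$. It is not needed later.

**Theorem 3.2.** *Let $h_1>\dots>h_d$ be the hook lengths of the diagonal boxes of $\lambda$, and let $k_1,\dots,k_l$ be the lengths of the nontrivial cycles of $\pi$. Then*
$$
|\hat\chi^\lambda(\pi)|\le\prod_{a=1}^l\ \sum_{j=1}^d\big(16\,h_j/n\big)^{k_a}.
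$$

*Proof.* Let $\Psi_j,\bar\Psi_j$ keep only the boxes with both coordinates $\ge j$. By Lemma 2.1 their norms are at most $\sqrt{h_j}$.

Changing one factor at a time, write $\operatorname{tr}(\Psi_j\bar\Psi_j)^r-\operatorname{tr}(\Psi_{j+1}\bar\Psi_{j+1})^r$ as a sum of $2r$ traces. Each has one factor supported on the $j$-th diagonal hook or its transpose. Split that factor into a single row and a single column, both of norm at most $\sqrt{h_j}$.

All entries are odd, so a cyclic rotation of the factors changes a trace only by a sign. Rotate the single row to the first place, or the single column to the last place. The trace is then one entry of the product, and its norm is at most $h_j^r$.

Hence $\|T_r\|\le4r\sum_jh_j^r$. It remains to use (3.2) and the inequality $4r(2e)^r\le16^r$ for $r\ge2$. ∎

## 4. Cumulants of characters

The sum in (0.1) can be exponentially smaller than the sum of the absolute values of its terms. For this reason we need to control its logarithm.

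For a symmetric function $F$ of tuples $\mathbf k$, define its *cumulant* $F^c$ recursively by
$$
F(\mathbf k)=\sum_P\ \prod_{S\in P}F^c(\mathbf k_S).\tag{4.1}
$$
Here $P$ runs over the set partitions of $\{1,\dots,l\}$, and $\mathbf k_S=(k_a)_{a\in S}$. Let $K_\lambda$ be the cumulant of $\mathbf k\mapsto p^\#_{\mathbf k}(\lambda)$.

We use the *forest formula* of Brydges–Kennedy [BK] and Abdesselam–Rivasseau [AR1]. For a polynomial $\phi$ in variables $w_{ab}$, $1\le a<b\le l$, it states that
$$
\phi(1,\dots,1)=\sum_{\mathcal T}I(\mathcal T),\qquad I(\mathcal T)=\int_{[0,1]^{\mathcal T}}\Big(\prod_{ab\in\mathcal T}\frac{\partial}{\partial w_{ab}}\,\phi\Big)(w(t))\,dt.\tag{4.2}
$$
The sum is over the forests $\mathcal T$ on $\{1,\dots,l\}$, with one variable $t_e$ for each edge $e$. The number $w(t)_{ab}$ is the minimum of $t_e$ along the path from $a$ to $b$, or zero if there is no path.

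We regard $w$ as a symmetric matrix with unit diagonal. For a set partition $P$, let $w_P$ be the $0$–$1$ matrix of its equivalence relation. The matrix $w(t)$ is the average over $u\in[0,1]$ of the matrices $w_P$ given by the components of $\{e:t_e>u\}$. Hence it is positive semidefinite.

**Theorem 4.1 (Cumulant Bound).** *For all $\lambda\vdash n$ and all $\mathbf k$,*
$$
|K_\lambda(\mathbf k)|\le(l-1)!\;n\,\big(60\,\gamma(\lambda)h(\lambda)\big)^{m}.
$$

*Proof.* For $l=1$ this follows from (3.3) and Lemma 2.4. Let $l\ge2$.

*Step 1: a sum over trees.* Take $l$ copies $\psi^a_\alpha,\bar\psi^a_\alpha$ of the generators, with matrices $\Psi^a,\bar\Psi^a$ and traces $T^a_r$. Define $\mathbb E_w$ as in (1.3), with the determinant
$$
\mathbb E_w\big[\psi^{a_1}_{\alpha_1}\bar\psi^{b_1}_{\beta_1}\psi^{a_2}_{\alpha_2}\bar\psi^{b_2}_{\beta_2}\cdots\big]=\det[w_{a_rb_s}\delta_{\alpha_r\beta_s}].
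$$
Put $\phi(w)=\mathbb E_w[T^1_{k_1}\cdots T^l_{k_l}]$. By Corollary 1.2,
$$
\phi(w_P)=\prod_{S\in P}p^\#_{\mathbf k_S}(\lambda).
$$
Apply (4.2) after setting to zero the variables that join different blocks of $P$. This shows that $\phi(w_P)$ is the sum of $I(\mathcal T)$ over the forests whose components refine $P$. Comparing with (4.1) by Möbius inversion, we get
$$
K_\lambda(\mathbf k)=\sum_{\text{trees }\mathcal T}I(\mathcal T).\tag{4.3}
$$

Differentiating the determinant gives
$$
\frac{\partial}{\partial w_{ab}}\mathbb E_wZ=\mathbb E_w\big[(\Delta_{ab}+\Delta_{ba})Z\big],\qquad\Delta_{ab}=\sum_{\alpha\in\lambda}\frac{\partial}{\partial\bar\psi^b_\alpha}\frac{\partial}{\partial\psi^a_\alpha}.
$$
View $T^a_{k_a}$ as a cyclic word with $2k_a$ letters $\Psi^a,\bar\Psi^a$. By the Leibniz rule, the integrand of $I(\mathcal T)$ is a sum over *schemes*. A scheme chooses, for each edge $ab$, a letter of word $a$ and a letter of the opposite kind in word $b$. No letter is chosen twice. The two chosen letters are deleted, and their indices are required to be the same box of $\lambda$.

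Each scheme contributes $\mathbb E_wZ$, where $Z$ has degree $2k-2(l-1)=2m+2$. By Cayley's formula, the total number of schemes over all trees is at most
$$
\sum_{\mathcal T}\prod_{ab\in\mathcal T}2k_ak_b=2^{l-1}k^{l-2}k_1\cdots k_l.\tag{4.4}
$$

*Step 2: each scheme gives one trace.* Root the tree at one of its leaves. For every other vertex $b$ we define a matrix $W_b$, working towards the root.

Read word $b$ cyclically, starting just after the letter paired with the parent of $b$ and omitting that letter. If a letter $\Psi^b$ is paired with a child $c$, replace it by $\Pi_\lambda W_c$. If a letter $\bar\Psi^b$ is paired with a child $c$, replace it by $\Pi_{\lambda'}W_c$. The resulting product is $W_b$.

These replacements carry out exactly the required summations over indices, because
$$
\operatorname{tr}(\bar\Psi^cW)=\sum_{(i,j)\in\lambda}\bar\psi^c_{ij}W_{ij},\qquad\operatorname{tr}(\Psi^cW)=\sum_{(i,j)\in\lambda}\psi^c_{ij}W_{ji}.
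$$

Make the same replacement in the word of the root $a$. That word has at least four letters and only one is replaced. So it still contains a letter $\bar\Psi^a$ followed cyclically by a letter $\Psi^a$. Cutting the word between them, we obtain
$$
Z=\pm\operatorname{tr}(\Psi^aB\bar\Psi^a),\tag{4.5}
$$
where $B$ is built from $2m$ letters by matrix products and $l-1$ truncations. There is a single overall sign, since every term of the sum over indices undergoes the same rearrangement of odd factors.

*Step 3: the estimate.* Since $w=w(t)$ is positive semidefinite with unit diagonal, there are real unit vectors $u_a\in\mathbb R^l$ with $w_{ab}=(u_a,u_b)$. Map our algebra to $\mathcal G_I$, where $I=\lambda\times\{1,\dots,l\}$, by
$$
\psi^a_\alpha\mapsto\sum_su_{as}\psi_{(\alpha,s)},\qquad\bar\psi^a_\alpha\mapsto\sum_su_{as}\bar\psi_{(\alpha,s)}.
$$
By multilinearity, this homomorphism carries $\mathbb E_w$ to $\mathbb E$. For each fixed $a$, the images of the generators are orthonormal.

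Lemmas 2.1 and 2.3 give $\|B\|\le\gamma^{l-1}h^m$ for the image of $B$; note that $\gamma(\lambda')=\gamma(\lambda)$. By (4.5) and Lemmas 2.2 and 2.4,
$$
|\mathbb E_wZ|\le2^{m+1}n\gamma^{l-1}h^m.
$$
With (4.3) and (4.4) this yields
$$
|K_\lambda(\mathbf k)|\le2^kk^{l-2}k_1\cdots k_l\;n\gamma^{l-1}h^m.
$$
Finally, $k^{l-1}\le(l-1)!\,e^k$ and $k_1\cdots k_l\le2^m$. The theorem follows from (3.1) and $8e^2<60$. ∎

## 5. Cumulants of products

In this section $n$ is fixed, and all tuples satisfy $k\le n/4$. Say that $F$ *has size* $a$ if
$$
|F^c(\mathbf k)|\le(l-1)!\;n^{1-l}a^m\qquad\text{for all such }\mathbf k.
$$
Multiplying $F$ by a factor of the form $f(k_1)\cdots f(k_l)$ multiplies $F^c$ by the same factor. So Theorem 4.1 shows that
$$
F_\lambda(\mathbf k)=n^{-l}p^\#_{\mathbf k}(\lambda)\quad\text{has size}\quad60\,\gamma(\lambda)h(\lambda).\tag{5.1}
$$

We also use the elementary bound
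$$
\#\{\sigma\in S(l):|\sigma|=r\}=e_r(1,2,\dots,l-1)\le\frac{(l^2/2)^r}{r!}.\tag{5.2}
$$

**Lemma 5.1.** *If $F_1$ and $F_2$ have sizes $a_1$ and $a_2$, then $F_1F_2$ has size $9a_1a_2$.*

*Proof.* Multiply the two expansions (4.1) and group the pairs $(P,Q)$ by their join. This gives
$$
(F_1F_2)^c(\mathbf k)=\sum_{P,Q}\ \prod_{S\in P}F_1^c(\mathbf k_S)\prod_{S\in Q}F_2^c(\mathbf k_S),
$$
summed over the pairs whose join has one block. For such a pair, $r=(l-|P|)+(l-|Q|)$ is at least $l-1$.

The product $\prod_{S\in P}(|S|-1)!$ counts the permutations whose cycles are the blocks of $P$. So (5.2) and the binomial theorem give
$$
|(F_1F_2)^c(\mathbf k)|\le(a_1a_2)^m\sum_{r\ge l-1}\frac{(l^2/n)^r}{r!}\le(a_1a_2)^m\,\frac{(l^2/n)^{l-1}}{(l-1)!}\,e^{l^2/n}.
$$
We have $l^{l-1}\le(l-1)!\,e^l$ and $l\le n/8$. Hence the right-hand side is at most $(l-1)!\,n^{1-l}(a_1a_2)^me^{17l/8}$. It remains to note that $e^{17/8}<9$ and $l\le m$. ∎

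**Lemma 5.2.** *The function $U(\mathbf k)=n^l/n^{\downarrow k}$ has size $60/n$.*

*Proof.* It suffices to show that $V(\mathbf k)=n^k/n^{\downarrow k}$ has size $60$. We have
$$
V(\mathbf k)=\prod_{b=1}^k\ \sum_{r\ge0}\Big(\frac{b-1}{n}\Big)^r.
$$
So $V$ is the total weight of the configurations in which each $b\in\{1,\dots,k\}$ chooses a finite sequence of smaller numbers. Each chosen term has weight $1/n$ and is viewed as an edge from $b$.

Divide $\{1,\dots,k\}$ into consecutive groups of sizes $k_1,\dots,k_l$. A configuration defines a graph on the groups, and it splits into independent configurations on the connected components of that graph. By (4.1), $V^c(\mathbf k)$ is the weight of the connected configurations.

A connected configuration has at least $l-1$ edges. Using $2k/n\le1/2$, we get
$$
0\le V^c(\mathbf k)\le\sum_{r\ge l-1}\binom{k+r-1}{r}\Big(\frac kn\Big)^r\le2^k\Big(\frac{2k}{n}\Big)^{l-1}\le(l-1)!\,n^{1-l}\,2^{k+l}e^k.
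$$
By (3.1), $2^{k+l}e^k\le(8e^2)^m\le60^m$. ∎

## 6. Asymptotics of Kronecker coefficients

Given $\lambda,\mu,\nu\vdash n$, define a polynomial $G$ and its formal logarithm by
$$
G(t)=\sum_{\pi\in S(n)}t^{|\pi|}\,\hat\chi^\lambda(\pi)\hat\chi^\mu(\pi)\hat\chi^\nu(\pi)=\sum_{m\ge0}G_mt^m,\qquad\log G(t)=\sum_{m\ge1}L_mt^m.
$$
Thus $G_0=1$, $L_1=G_1$, $L_2=G_2-G_1^2/2$, and all the $L_m$ are real. By (0.1),
$$
G(1)=\frac{n!\,g(\lambda,\mu,\nu)}{\dim\lambda\,\dim\mu\,\dim\nu}.
$$

**Theorem 6.1 (Positivity Theorem).** *There is an absolute constant $C$ with the following property. If the number $\varepsilon$ of (0.4) satisfies $C\varepsilon\le1$, then $g(\lambda,\mu,\nu)>0$ and*
$$
|\log G(1)-L_1-\dots-L_r|\le n(C\varepsilon)^{r+1}\qquad\text{for every integer }r\text{ with }0\le r\le n/8.
$$

*Proof.* Put
$$
\delta=2\cdot9^4\cdot60^5\,\varepsilon,\qquad\eta=8e^{16}\delta,\qquad m_0=\lfloor n/8\rfloor,
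$$
and define $C$ by $C\varepsilon=4\eta$. The hypothesis says that $\eta\le1/4$.

*Step 1: the coefficients of the logarithm.* Let $F=F_\lambda F_\mu F_\nu U^2$. By (5.1) and Lemmas 5.1 and 5.2, it has size $\delta/2$. If $\pi$ has nontrivial cycle lengths $\mathbf k$, then (1.1) gives
$$
n^lF(\mathbf k)=n^{\downarrow k}\,\hat\chi^\lambda(\pi)\hat\chi^\mu(\pi)\hat\chi^\nu(\pi).
$$
There are $n^{\downarrow k}/(k_1\cdots k_l)$ ordered lists of disjoint cycles with lengths $k_1,\dots,k_l$. Hence
$$
G(t)=1+\sum_{l\ge1}\frac{n^l}{l!}\sum_{\mathbf k:\ k\le n}\frac{F(\mathbf k)}{k_1\cdots k_l}\,t^{k-l}.
$$
The terms of degree $m\le m_0$ involve only tuples with $k\le2m\le n/4$. For these $m$ the exponential formula gives
$$
L_m=\sum_{l\ge1}\frac{n^l}{l!}\sum_{\mathbf k:\ k-l=m}\frac{F^c(\mathbf k)}{k_1\cdots k_l}.
$$
There are $2^{m-1}$ tuples in all, and each contributes at most $n(\delta/2)^m$ in absolute value. Therefore
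$$
|L_m|\le n\delta^m,\qquad1\le m\le m_0.\tag{6.1}
$$

*Step 2: the tails.* The entire function
$$
\widetilde G(t)=\exp\sum_{m=1}^{m_0}L_mt^m
$$
has the same Taylor coefficients as $G$ up to degree $m_0$. By (6.1), $|\widetilde G|\le e^n$ on the circle $|t|=1/(2\delta)$. So its $m$-th coefficient is at most $e^n(2\delta)^m$ in absolute value. Also $\widetilde G(1)\ge e^{-n}$.

For $G$ itself, Theorem 3.1 and (5.2) give, for all $m$,
$$
|G_m|\le\frac{(n^2/2)^m}{m!}\Big(\frac{30^3h(\lambda)h(\mu)h(\nu)}{n^3}\Big)^m\le\frac{(n\delta)^m}{m!}\le e^n\delta^m.
$$
Summing both tails and using $n\le8(m_0+1)$, we find
$$
\Big|\frac{G(1)}{\widetilde G(1)}-1\Big|\le4e^{2n}(2\delta)^{m_0+1}\le\eta^{m_0+1}\le\frac14.
$$
Thus $G(1)>0$, and $|\log G(1)-\log\widetilde G(1)|\le2\eta^{m_0+1}$. For $r\le m_0$ we conclude from (6.1) that
$$
|\log G(1)-L_1-\dots-L_r|\le2n\delta^{r+1}+2\eta^{r+1}\le n(4\eta)^{r+1}.\qquad∎
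$$

**Example 6.2.** The hypothesis is sharp for rectangles, up to the value of $C$. Let $n=a^3+a$, and let $\lambda$ have $a$ columns of length $a^2+1$. By Schur–Weyl duality, $g(\lambda,\lambda,\lambda)$ is the multiplicity of $V_{\lambda'|a}\otimes V_{\lambda'|a}\otimes V_{\lambda'|a}$ in the $GL(a)^3$-module $\Lambda^n(\mathbb C^a\otimes\mathbb C^a\otimes\mathbb C^a)$. This module is zero because $n>a^3$. On the other hand,
$$
\varepsilon=\frac{(a^2+a)^3}{(a^3+a)^2}\to1,\qquad h(\lambda)\sim n^{2/3}.
$$

**Corollary 6.3.** *There are constants $c,c'>0$ such that the following holds for $n\ge2$.*

1. *If $\lambda,\mu,\nu$ have at most $cn^{2/3}/\log n$ rows and columns, then $g(\lambda,\mu,\nu)>0$.*
2. *Among all triples of partitions of $n$, the proportion with $g=0$ is $O\big(\exp(-c'n^{1/6}/\log n)\big)$.*

*Proof.* The first claim follows from Theorem 6.1, since $\gamma=O(\log n)$.

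Let $p(n)$ be the number of partitions of $n$. At most $\sum_{j>u}p(n-j)$ partitions have first row longer than $u$, and the same holds for the first column. By the Hardy–Ramanujan asymptotics and the inequality $\sqrt{n-u}\le\sqrt n-u/(2\sqrt n)$, this sum is $O(n^2e^{-u/\sqrt n})\,p(n)$. Now take $u=cn^{2/3}/\log n$. ∎

For $\lambda\vdash n$ put
$$
x_\lambda=\sqrt n\;\hat\chi^\lambda\big((1\,2)\big),\qquad y_\lambda=n\,\hat\chi^\lambda\big((1\,2\,3)\big).
$$
By Theorem 3.1 these numbers are bounded on balanced diagrams. They are computed from (1.1) and the classical formulas
$$
p^\#_{(2)}(\lambda)=2\sum_{(i,j)\in\lambda}(j-i),\qquad p^\#_{(3)}(\lambda)=3\sum_{(i,j)\in\lambda}(j-i)^2-\frac32n(n-1).\tag{6.2}
$$

**Corollary 6.4.** *Fix $A$. Uniformly over all $\lambda,\mu,\nu\vdash n$ with at most $A\sqrt n$ rows and columns,*
$$
g(\lambda,\mu,\nu)=\frac{\dim\lambda\,\dim\mu\,\dim\nu}{n!}\,\exp\Big(\frac{\sqrt n}{2}X+X^2+\frac{y_\lambda y_\mu y_\nu}{3}-\frac Y4+o(1)\Big)
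$$
*as $n\to\infty$, where*
$$
X=x_\lambda x_\mu x_\nu,\qquad Y=(2y_\lambda+1)x_\mu^2x_\nu^2+(2y_\mu+1)x_\lambda^2x_\nu^2+(2y_\nu+1)x_\lambda^2x_\mu^2.
$$

*Proof.* Here $\varepsilon=O(n^{-1/2}\log^3n)$. So Theorem 6.1 with $r=2$ gives $\log G(1)=L_1+L_2+o(1)$. First,
$$
L_1=\frac{n^{\downarrow2}}{2n^{3/2}}X=\frac{\sqrt n}{2}X+o(1).
$$
The 3-cycles contribute $y_\lambda y_\mu y_\nu/3+o(1)$ to $G_2$.

Squaring the sum of all transpositions gives $(p^\#_{(2)})^2=p^\#_{(2,2)}+4p^\#_{(3)}+2n^{\downarrow2}$. Hence
$$
p^\#_{(2,2)}(\lambda)=\frac{(n^{\downarrow2})^2}{n}\Big(x_\lambda^2-\frac{4y_\lambda+2}{n}+O(n^{-2})\Big).
$$
There are $n^{\downarrow4}/8$ products of two disjoint transpositions, and $(n^{\downarrow2})^4/(n^{\downarrow4})^2=1+8/n+O(n^{-2})$. So their contribution to $G_2$ is
$$
\frac{(n^{\downarrow2})^2}{8n^3}\Big(X^2+\frac{8X^2-2Y}{n}+O(n^{-2})\Big)=\frac{G_1^2}{2}+X^2-\frac Y4+o(1).
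$$
Since $L_2=G_2-G_1^2/2$, the result follows. ∎

**Example 6.5.** Squares and staircases are self-conjugate, so $x_\lambda=0$. The sum of $(j-i)^2$ over the boxes is asymptotic to $n^2/6$ for a square and to $n^2/3$ for a staircase. By (6.2), $y_\lambda$ tends to $-1$ and $-1/2$ respectively. This proves (0.6).

The hook formula gives $\dim\lambda\ge n!/h(\lambda)^n=\sqrt{n!}\,e^{-O(n)}$, and always $\dim\lambda\le\sqrt{n!}$. Hence $g(\lambda,\lambda,\lambda)=\sqrt{n!}\,e^{-O(n)}$ in both cases, as Pak and Panova conjectured.

**Corollary 6.6.** *For any three Plancherel sequences, $g(\lambda,\mu,\nu)=\sqrt{n!}\,e^{-O(\sqrt n)}$.*

*Proof.* Choosing the first row of a standard tableau gives $\dim\lambda\le\binom n{\lambda_1}\sqrt{(n-\lambda_1)!}$. Hence
$$
(\dim\lambda)^2/n!\le(e^2n/\lambda_1^2)^{\lambda_1}.
$$
The right-hand side is at most $e^{-2\lambda_1}$ when $\lambda_1\ge e^2\sqrt n$. The same holds for the first column, so Plancherel sequences are balanced. Now apply Corollary 6.4. ∎

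## 7. Concluding remarks

### 1. The logarithmic factors

The factors $\gamma$ enter only through Lemma 2.3, and they are absent from Theorem 3.1. For diagrams with a bounded number of distinct parts, Theorem 6.1 and Example 6.2 locate the threshold for $h(\lambda)h(\mu)h(\nu)$ up to a constant. For general diagrams a gap of order $\log^3n$ remains. We do not know whether $\gamma$ can be removed from Theorem 4.1.

### 2. The constants

The constant $C$ in Theorem 6.1 is explicit but very large, and we have not tried to reduce it. The theorem therefore says nothing about small $n$. Theorems 3.1, 3.2, and 4.1 hold for every $n$.

### 3. Long rows and columns

Theorem 3.1 gives no information when $h(\lambda)\ge n/30$. In that range the bounds of Roichman [Ro] and Larsen–Shalev [LSh], which have a different form, remain the appropriate ones.

Theorem 6.1 does allow one of the three diagrams to be far from balanced. If $\lambda$ and $\mu$ have at most $A\sqrt n$ rows and columns, then $\chi^\lambda\chi^\mu$ contains every $\chi^\nu$ with $h(\nu)\le c_A\,n/\log^3n$.
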